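\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tth}{\tilde\theta}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\begin{document}

\title[Small perturbations of the Riesz kernel]{Small perturbations of the Cauchy and Riesz kernels that are bounded on unrectifiable sets}
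\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $0<s<d$ we construct a smooth Calder\'on--Zygmund kernel $m(x)x/|x|^{s+1}$ on $\bR^d$, with $m$ real and arbitrarily close to $1$ in the supremum norm, whose singular integral is $L^2$ bounded on a compact set of positive finite $s$-dimensional measure and zero lower density. In high codimension $m$ can be a polynomial in $x/|x|$. Thus the David--L\'eger theorem, the David--Semmes conjecture for sets of finite measure, and the Mateu--Prat--Verdera conjecture all become false after a uniformly small change in the strength of the kernel.
\end{abstract}

\maketitle

\section{Introduction}

Non-homogeneous Calder\'on--Zygmund theory starts from a measure $\mu$ on $\bR^d$ with
\begin{equation}\label{growth}
\mu(B(x,r))\le Cr^s
\end{equation}
and a singular integral that is bounded on $L^2(\mu)$. Its analytic part closely follows the homogeneous theory. Weak type estimates \cite{NTV98}, the $T1$ theorem \cite{NTV03,Tol01}, and sparse domination \cite{VZ} require no lower bound in \eqref{growth}. This article concerns the geometric part: which measures admit such a bounded operator in the first place?

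For the Riesz kernel $R(x)=x/|x|^{s+1}$ the expected answer is the following.
\begin{itemize}
\item[$(*)$] If $0<\cH^s(E)<\infty$ and the operator is bounded on $L^2(\cH^s|_E)$, then $s$ is an integer and $E$ is rectifiable.
\end{itemize}
For $s=1$ this follows from the David--L\'eger theorem \cite{Leg}, on which the solution of Vitushkin's conjecture \cite{Dav98} rests, and for $s<1$ it is due to Prat \cite{Pra}. Both results use symmetrization of the kernel. For $d-1<s<d$ and $s=d-1$ it was proved, using a maximum principle, by Eiderman, Nazarov, and Volberg \cite{ENV} and by Nazarov, Tolsa, and Volberg \cite{NToV}, respectively. In general, $(*)$ for integer $s$ is the David--Semmes conjecture for sets of finite measure, see \cite{Tol26}. For non-integer $s$ it is the qualitative form of the Mateu--Prat--Verdera conjecture, which predicts that boundedness is equivalent to
\begin{equation}\label{wolff}
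\int_Q\int_0^\infty\Big(\frac{\mu(Q\cap B(x,r))}{r^s}\Big)^p\frac{\mathrm dr}{r}\dif\mu(x)\le C\mu(Q)\quad\text{for all cubes }Q
\end{equation}
with $p=2$, see \cite{MPV,JNRT}.

For Ahlfors regular sets much more is known. Vihtil\"a \cite{Vih} excluded all non-integer $s$, and a recent preprint \cite{OAI} treats the integers $2\le s\le d-2$. Vihtil\"a's proof needs neither symmetrization nor a maximum principle. It only uses that $R$ is a repulsive central force of the right size. One may therefore hope for an equally robust proof of $(*)$, for instance through the reflectionless measures of Jaye and Nazarov \cite{JN19}.

Kernels for which $(*)$ fails have been found by Huovinen \cite{Huo}, David \cite{Dav01}, Jaye and Nazarov \cite{JN18}, and Mateu and Prat \cite{MaP}. They do not rule out such a proof, because they are far from $R$: they either vanish in some directions or, like $\bar z/z^2$ in \cite{JN18}, produce no field inside a uniformly charged ball. For a repulsive central kernel $K$ neither mechanism is available. Indeed, if $\nu\neq0$ has bounded density and compact support, then
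\[
\int\ip{x}{K*\nu(x)}\dif\nu(x)=\tfrac12\iint\ip{x-y}{K(x-y)}\dif\nu(x)\dif\nu(y)>0 .
\]
We show that $(*)$ nevertheless fails for such kernels, even arbitrarily close to $R$.

\begin{theorem}\label{main}
Let $0<s<d$ and $\eps>0$.
\begin{enumerate}
\item[(a)] There are an even real function $m\in C^\infty(\bR^d\setminus\{0\})$ with
\[
|m-1|\le\eps,\qquad m(qx)\equiv m(x)\ \text{ for some }q\in(0,1),
\]
and a compact set $E$ with $0<\cH^s(E)<\infty$, such that the singular integral with kernel $mR$ is bounded on $L^2(\cH^s|_E)$. The measure $\cH^s|_E$ satisfies \eqref{growth} and has zero lower $s$-density at every point.
\item[(b)] If $d\ge21s+3$, then $m$ can be chosen homogeneous of degree $0$. Moreover, such a set $E$ then exists for every even real $0$-homogeneous function that is close enough to $m$ in $C^1(S^{d-1})$. In particular, $m$ can be a polynomial in $x/|x|$.
\end{enumerate}
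\end{theorem}

The invariance under dilation by $q$ gives $|\nabla^j(mR)(x)|\le C_j|x|^{-s-j}$ for all $j$.

\begin{cor}\label{cor}
If $s$ is an integer, then $E$ is purely $s$-unrectifiable. In particular, there is a smooth Calder\'on--Zygmund kernel $m(z)/z$ on $\bC$, with $1-\eps\le m\le1+\eps$, that is $L^2$ bounded on a purely unrectifiable compact set of positive finite length.

For every $s$ the measure $\cH^s|_E$ violates \eqref{wolff} for all $0<p<\infty$. For the kernels in part \textup{(b)} there are non-zero reflectionless measures with growth \eqref{growth}, also when $s\notin\bZ$.
\end{cor}

So the analogue of \cite[Question 1.2(a)]{JN19} for these kernels has a negative answer. On the other hand, Vihtil\"a's theorem holds for all of them (Section~\ref{AD}). The homogeneous and the non-homogeneous problems thus have different answers for one and the same kernel.

We do not decide $(*)$ for the Riesz kernel itself. The theorem shows that no proof of it, in any dimension, can be stable under uniformly small perturbations. Smallness in the supremum norm cannot in general be upgraded to smallness in $C^1$, because for $s<1$ the pointwise lower bound for the symmetrized kernel in \cite{Pra} survives such perturbations.

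Theorem~\ref{main} is deduced from the following finite statement.

\begin{prop}\label{gadget}
There is a function $m$ as in Theorem~\ref{main}\textup{(a)}, or as in part \textup{(b)} if $d$ is even and $d>21s+1$, and there are constants $C_0$ and $g>1$, with the following property. For every $H=g^k$, $k\ge1$, there is a probability measure $\nu$, which is a combination of uniform measures on finitely many disjoint closed balls in $B(0,2)$, such that
\begin{enumerate}
\item[(i)] $\nu(B(x,r))\le C_0Hr^s$ for all $x$ and $r$;
\item[(ii)] $|(mR)*\nu|\le C_0$ on $\supp\nu$;
\item[(iii)] for some $r_*>0$ we have $\nu\{x:\nu(B(x,r_*))\ge Hr_*^s/C_0\}\ge H^{-1/2}$.
\end{enumerate}
\end{prop}

The measure $\nu$ lives on a Cantor type set whose generations are grouped in blocks of length $L$. By a stopping time, the Riesz forces created in one block add up to $O(L^{2/3})$ times the density along \emph{every} branch. The price is a rapid loss of density on a few branches, and this is where non-homogeneity enters. The perturbation creates narrow wells, through which the preceding block can exert a force of order $\eps L$. We move the pieces of the set inside these wells until the forces cancel. The cancellation has to be exact, and we obtain it from Brouwer's theorem. Pinning a configuration by steep wells is an idea familiar from the anti-integrable limit of Aubry and Abramovici \cite{AA}.

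\section{Notation and preliminaries}

\subsection{Singular integrals}
Let $K$ be odd, with $|K(x)|+|x||\nabla K(x)|\le C|x|^{-s}$. Put $T_r\mu(x)=\int_{|x-y|>r}K(x-y)\dif\mu(y)$. The singular integral $T$ is called bounded on $L^2(\mu)$ if the maps $f\mapsto T_r(f\mu)$ are bounded uniformly in $r>0$. For a finite measure with \eqref{growth} and a compactly supported Lipschitz function $f$, let
\[
\ip{T\mu}{f}_\mu=\tfrac12\iint K(y-z)(f(y)-f(z))\dif\mu(y)\dif\mu(z).
\]
By \eqref{growth}, the region $|y-z|\le r$ contributes $O(r)$ to this integral. Hence the expression is continuous along weakly convergent sequences of probability measures that satisfy \eqref{growth} uniformly.

We use a special case of the non-homogeneous $T1$ theorem \cite{NTV03,Tol01}: if $\mu$ is finite and satisfies \eqref{growth}, and $\sup_r\|T_r\mu\|_{L^\infty(\mu)}<\infty$, then $T$ is bounded on $L^2(\mu)$. The next lemma combines this with the usual Cotlar argument, cf.\ \cite{NTV98}.

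\begin{lemma}\label{T1}
Let $\mu$ be finite and satisfy \eqref{growth}. If $|\ip{T\mu}{f}_\mu|\le C\int|f|\dif\mu$ for all $f$ as above, then $T$ is bounded on $L^2(\mu)$.
\end{lemma}
\begin{proof}
Fix $x\in\supp\mu$ and $r>0$. Let $t=3^ir$ with the least $i\ge0$ such that $\mu(B(x,3t))\le3^{s+1}\mu(B(x,t))$. The densities of the balls $B(x,3^{i'}r)$, $i'\le i$, increase geometrically, so $|T_r\mu(x)-T_{3t}\mu(x)|\le C$.

Take a $1/t$-Lipschitz function $f$ with $\mathbf 1_{B(x,t)}\le f\le\mathbf 1_{B(x,2t)}$. The pairs $y,z\in B(x,3t)$ contribute $O(\mu(B(x,3t)))=O(\int f\dif\mu)$ to $\ip{T\mu}{f}_\mu$. The other pairs contribute $(T_{3t}\mu(x)+O(1))\int f\dif\mu$. Hence $|T_r\mu(x)|\le C$.
\end{proof}

\subsection{A model distribution}
Let $Z'$ be the union of the $2d$ closed balls $B(\pm e_i,r_0)$, and let $Z=B(0,\frac12)\cup Z'$, also closed. Let $\rho$ be the normalized Lebesgue measure on $Z$, and put
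\[
F=R*\rho,\qquad M(x)=\int(x-y)\otimes(x-y)\dif\rho(y).
\]
Then $F$ is continuous and odd, and $M(x)\ge cI$. By symmetrization, every antisymmetric matrix $A$ satisfies
\begin{equation}\label{notorque}
\int\ip{Ax}{F(x)}\dif\rho(x)=0.
\end{equation}

\begin{lemma}\label{nondeg}
If $r_0$ is small, then $\ip{Ax}{F(x)}$ is non-constant on $Z'$ for every antisymmetric $A\ne0$.
\end{lemma}
\begin{proof}
Choose $e=e_i$ with $|Ae|\ge c|A|$. The field of the central ball is parallel to $x$ and contributes nothing. The field $f$ of $B(e,r_0)$ is parallel to $x-e$, so $\ip{Ax}{f(x)}=\ip{Ae}{f(x)}$. At the points $e\pm r_0Ae/|Ae|$ this takes opposite values of size at least $cr_0^{d-s}|A|$. The remaining balls contribute $O(r_0^d|A|)$.
\end{proof}

Fix such an $r_0<1/4$ with $\rho(Z')\le1/10$. Let $\varphi_A$ vanish on $Z\setminus Z'$ and equal $\ip{Ax}{F(x)}$ minus its mean over $Z'$ on $Z'$. By the lemma,
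\begin{equation}\label{inner}
(A,A'):=\int\varphi_A\varphi_{A'}\dif\rho=\int\varphi_A(x)\ip{A'x}{F(x)}\dif\rho(x)
\end{equation}
is an inner product on antisymmetric matrices. We write $\|A\|$ for its norm.

\subsection{Parameters}
We will obtain $|m-1|\le C\eps$, which is enough, and we assume $C\eps\le1/2$. We choose a large integer $L$, then a small $\delta>0$, and finally a small $\lambda$ with $1/\lambda\in\bZ$.

In Sections~\ref{kernels} and~\ref{equil}, the constants $c$, $C$ and those in $O(\cdot)$ depend only on $d$ and $s$. A subscript $L$ allows dependence on $L$ and $\eps$ as well. The symbol $o(1)$ refers to $\lambda\to0$ with $\eps,L,\delta$ fixed. It is uniform in everything else, in particular in the number $k$ of Proposition~\ref{gadget}.

Fix $\gamma\in(s/d,1)$, with $\gamma=1/2$ in case (b), and put
\[
\eta=\lambda^\gamma,\qquad \ell_j=\lambda^{jL},\qquad h_j=\eta\lambda^{jL-1}.
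\]
Thus $\ell_j=o(h_j)$. The levels $n$ with $jL\le n<(j+1)L$ form \emph{block} $j$.

\section{The kernels}\label{kernels}

For $t\in\{\frac14,1,2\}$ let $\eta_t$ be the integer multiple of $\eta$ closest to $(t|Z|\lambda^s)^{1/d}$. Consider the points of $\eta_t\bZ^d$ at distance at least $\eta_t$ from $\bR^d\setminus Z$. The \emph{digit sets} $D_{n,t}$, $n\ge0$, will be obtained by moving each of these points by at most $\eta_t/10$. We put $D_n=\bigcup_tD_{n,t}$.

Each $D=D_{n,t}$ is $c\lambda^{s/d}$-separated. Its cardinality is $(1+o(1))\lambda^{-s}/t$ and does not depend on $n$, and its normalized counting measure tends weakly to $\rho$. Uniformly in $a\in D$ we have
\begin{equation}\label{riemann}
\frac1{\#D}\sum_{a'\ne a}|a-a'|^{-s}\le C,\qquad
\frac1{\#D}\sum_{a'\ne a}R(a-a')=F(a)+o(1),
\end{equation}
because, by separation, the terms with $|a-a'|\le r$ contribute $O(r^{d-s})$.

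Suppose that we are also given a finite set $\cU\subset B(0,1)$ and an orthogonal matrix $J$. For $n$ in block $j$, a \emph{reference difference of level $n$} is a vector
\begin{equation}\label{ref}
z=\sum_{l=n}^{(j+2)L-1}\lambda^l(a_l-a_l')+h_{j+1}J(u-u'),
\end{equation}
where $a_l,a_l'\in D_l$, $u,u'\in\cU$, and $a_n\ne a_n'$ lie in the same set $D_{n,t}$. With $\zeta=a_n-a_n'$ we have
\begin{equation}\label{zeta}
\lambda^{-n}z=\zeta+O(\eta),\qquad c\lambda^{s/d}\le|\zeta|\le5/2 .
\end{equation}

\begin{lemma}\label{wells}
In both cases of Proposition~\ref{gadget} one can choose the digit sets, an $o(1)$-dense set $\cU\subset B(0,1)$, the matrix $J$, and the function $m$ so that $W=(m-1)R$ has the following property. For every reference difference \eqref{ref} and $|p|\le1/4$,
\begin{equation}\label{W}
W(z+h_{j+2}Jp)=-\eps\lambda^{-ns}\big(\ip\zeta p\,\zeta+o(1)\big),
\end{equation}
and the left-hand side is $C\lambda^{-ns}$-Lipschitz in $p$.
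\end{lemma}

\begin{proof}[Proof in case \textup{(a)}]
Leave the grid points where they are, and take $J=I$ and $\cU=\lambda^L\bZ^d\cap B(0,1)$. Then $z\in h_{j+2}\bZ^d$.

Let $\psi:\bR^d\to\bR^d$ be smooth, odd, and $\bZ^d$-periodic, with $\psi(p)=p$ for $|p|\le1/4$. Let $0\le\chi\le1$ be smooth, supported in $(4\lambda,4)$, and equal to $1$ on $[5\lambda,3]$. Put
\[
m(x)=1-\eps\sum_{n\in\bZ}\chi\Big(\frac{|x|}{\lambda^n}\Big)\Big|\frac x{\lambda^n}\Big|^{s+1}
\Big\langle\frac x{\lambda^n},\psi\Big(\frac x{h_{\lfloor n/L\rfloor+2}}\Big)\Big\rangle .
\]
The terms have disjoint supports. So $m$ is smooth and even, $|m-1|\le C\eps$, and $m(\lambda^Lx)=m(x)$. For $x=z+h_{j+2}p$ and $y=\lambda^{-n}x=\zeta+O(\eta)$ we have exactly $W(x)=-\eps\lambda^{-ns}\ip yp\,y$.
\end{proof}

\begin{proof}[Proof in case \textup{(b)}]
Since $d$ is even, we can take $J$ orthogonal and antisymmetric. For $0\le n<2L$, move all grid points independently and uniformly within distance $\eta_t/10$. Extend $D_{n,t}$ with period $2L$ in $n$. Let $\cU$ consist of $\lceil\log(1/\lambda)\rceil$ independent uniform points of $B(0,1)$.

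Let $a\ne a'$ lie in one digit set, and let $w=b_1-b_2-b_3+b_4$, with all $b_i$ in one $D_l$ or all in $J\cU$. Suppose that some point other than $a,a'$ remains in $w$ after formal cancellation. Conditioning on all other points, we see that
\begin{equation}\label{generic}
\dist(w,\bR(a-a'))\ge\lambda^{1/3}
\end{equation}
fails with probability at most $C\lambda^{(1/3-s/d)(d-1)}$. There are at most $C_L\lambda^{-6s}$ such configurations, and $(d-1)/3>7s$. So we can fix a choice for which \eqref{generic} always holds and $\cU$ is $o(1)$-dense.

For a reference difference $z$ of level $n<2L$, put $y=\lambda^{-n}z$, $\sigma=\lambda^{-n}h_{j+2}$, and
\[
q_y(x)=\frac1\sigma\Big(\frac{|y|^2}{\ip xy}\,x-y\Big)\in y^\perp .
\]
The double cone $\Gamma_y=\{|q_y|\le1\}$ has aperture $O(\sigma\lambda^{-s/d})$. We claim that two such cones $\Gamma_y$, $\Gamma_{y'}$ are disjoint unless the levels agree and $y'=\pm y$.

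By \eqref{zeta}, $\Gamma_y$ lies within angle $O(\lambda^{1/2-s/d})=o(\lambda^{1/3})$ of $\bR\zeta$. If the unordered pairs of leading digits differ, the claim therefore follows from \eqref{generic}. Otherwise the levels agree, and after a change of sign $y$ and $y'$ have the same $\zeta$. Then $y-y'$ is a sum of terms $\kappa w$, with $w$ as above and with scales $\kappa$ that decrease by a factor of at least $\lambda^{-1/2}$ from term to term. Take the first term that does not cancel formally. It does not involve $D_n$, so \eqref{generic} gives $\dist(y',\bR y)\ge\kappa\lambda^{1/3}/2$. Since $\sigma\le\kappa\lambda^{1/2}$, the claim follows again.

Let $0\le\beta\le1$ be smooth and even, supported in $\{|q|<1\}$, and equal to $1$ for $|q|\le1/2$. Define
\[
m(x)=1-\eps|y|^{s+1}\ip{Jy}{q_y(x)}\,\beta(q_y(x))\quad\text{on }\Gamma_y,
\]
and $m=1$ outside the cones. The formula is unchanged under $y\mapsto-y$. So $m$ is well defined, smooth, even, and $0$-homogeneous, and $|m-1|\le C\eps$.

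The vector $q_y(y+\sigma Jp)$ is the projection of $Jp$ to $y^\perp$ divided by $1+\sigma\ip{Jp}y/|y|^2$. Since $Jy\perp y$, $\ip{Jy}{Jp}=\ip yp$, and $\sigma=o(|y|)$, we obtain \eqref{W} and the Lipschitz bound. The levels $n\ge2L$ follow by homogeneity. By \eqref{zeta}, both properties persist if $m$ is changed by at most $\lambda^{s+1}$ in $C^1(S^{d-1})$.
\end{proof}

From now on $K=mR$. Besides Lemma~\ref{wells}, the next section uses only that $K$ is odd, continuous away from $0$, parallel to $R$, and satisfies $|K|\le2|R|$.

\section{Measures in equilibrium}\label{equil}

\subsection{The stopping time}
Fix $k\ge1$. We construct a tree of words $(a_0,a_1,\dots)$ of length $(2k+1)L$. A \emph{cell} of level $n$ consists of the words with given digits $a_0,\dots,a_{n-1}$. It has a type $t$, and its children correspond to the digits $a_n\in D_{n,t}$.

For $n$ in block $j$, call the cell \emph{stopped} if
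\[
|F(a_{jL})+\dots+F(a_l)|>L^{2/3}\quad\text{for some }l\text{ with }jL\le l<n.
\]
The type is defined as follows.
\begin{itemize}
\item $t=1$ if the cell is not stopped and $n$ is not the last level of its block.
\item $t=2$ if it is not stopped, $n$ is the last level of its block, $j<k$, and $a_{jL}\notin Z'$.
\item $t=1/4$ in all other cases.
\end{itemize}

Let $\pi$ be the probability that divides the mass of each cell equally among its children. For a cell $Q$ of level $n$ put $\theta(Q)=\pi(Q)\lambda^{-ns}$. Passing to a child multiplies $\theta$ by $t+o(1)$. Along a given word, $Q^n$ is the cell of level $n$ and $\theta_n=\theta(Q^n)$.

Let $\cQ_j$ be the family of cells of level $jL$, and write $Q_j=Q^{jL}$. For $S\in\cQ_{j+1}$ let $\hat S\in\cQ_j$ be its ancestor. For $P\in\cQ_j$ let $\cQ(P)=\{S:\hat S=P\}$. The \emph{load} and the \emph{stiffness} of $S\in\cQ_{j+1}$ are
\[
\Lambda(S)=\sum_{n\text{ in block }j}\theta_nF(a_n),\qquad
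\mathbf M(S)=\sum_{n\text{ in block }j}\theta_nM(a_n).
\]
Until the stop $\theta_n=(1+o(1))\theta(\hat S)$, and afterwards $\theta_n$ decreases geometrically. The stop cannot occur in the first $cL^{2/3}$ steps. Also, $\theta_n\ge\theta(S)/3$ throughout the block. Therefore
\begin{equation}\label{load}
|\Lambda(S)|\le CL^{2/3}\theta(\hat S),\qquad
\mathbf M(S)\ge c\max\big(L\theta(S),L^{2/3}\theta(\hat S)\big)I .
\end{equation}
The mean of $F$ over each digit set is $o(1)$. So for $P\in\cQ_j$ and a $\pi$-random $S\in\cQ(P)$,
\begin{equation}\label{condload}
\bE\big(\Lambda(S)\mid a_{jL}=a\big)=\theta(P)(F(a)+o(1)).
\end{equation}

Put $U=0$ on $\cQ_1$. For $S\in\cQ_j$, $j\ge2$, choose $U(S)\in\cU$ with
\begin{equation}\label{U}
U(S)=\big(\eps\mathbf M(\hat S)\big)^{-1}\Lambda(S)+o(1).
\end{equation}
By \eqref{load}, $|U|\le C\eps^{-1}L^{-1/3}+o(1)\le1/40$ if $L$ is large. By \eqref{condload}, the $\pi$-mean of $U$ over each $\cQ(P)$ is $o(1)$.

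\subsection{The free parameters}
Let $P\in\cQ_j$. Denote by $\cR_P$ the space of functions on $\cQ(P)$ of the form $b+Aa_{jL}$, where $b\in\bR^d$ and $A$ is antisymmetric. Let $\Pi_P$ be the orthogonal projection in $L^2(\pi)$ onto $\cR_P^\perp$. The covariance of $a_{jL}$ is at least $cI$, so $\|\Pi_P\|_{L^\infty\to L^\infty}\le C$.

For each $P\in\cQ_j$ with $1\le j\le2k-1$ we introduce two parameters: a function $v$ on $\cQ(P)$ and an antisymmetric matrix $A_P$, subject to
\begin{equation}\label{box}
v\in\cR_P^\perp,\qquad\|v\|_\infty\le1/40,\qquad\|A_P\|\le\delta .
\end{equation}
For $j=0$ and $j=2k$ both are zero. The function $v$ will remove the residual forces, and $A_P$ the residual torque.

At the first level below each $P\in\cQ_j$ we multiply the conditional probability of the digit $a$ by $1+\varphi_{A_P}(a)-b_P\mathbf 1_{Z'}(a)$. Here $b_P=o(1)$ is chosen to preserve the total mass. Digits outside $Z'$ keep their probability, and all other levels are unchanged. We spread the resulting mass of each word uniformly over the ball of radius $\ell_{2k+1}$ centered at
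\[
\sum_n\lambda^na_n+\sum_{j=1}^{2k+1}J\big(h_jU(Q_j)+h_{j+1}v(Q_j)\big).
\]
This defines the measure $\nu$.

We identify each cell with the union of its balls. A cell of level $n$ has diameter at most $C\lambda^n$. Put $\tth(Q)=\nu(Q)\lambda^{-ns}$, $\tth_n=\tth(Q^n)$, and $\kappa(Q)=\tth(Q)/\theta(Q)$. Note that $\tth_n\le10\,\tth_{n+1}$. We write $\bE^\nu_Q$ and $\bE^\pi_Q$ for means over $Q$.

Suppose that the words of $x$ and $y$ first differ at level $n$, in block $j$. With $\zeta=a_n(x)-a_n(y)$ we have $x-y=\lambda^n(\zeta+O(\eta))$, and $\eta=o(|\zeta|)$. If $j\le2k-1$, then more precisely
\[
x-y=z+h_{j+2}J(p(x)-p(y)),\qquad p=v(Q_{j+1})+U(Q_{j+2})+o(1).
\]
Here $z$ is a reference difference that depends only on $Q_{j+2}(x)$ and $Q_{j+2}(y)$, and $|p(x)-p(y)|\le1/4$.

Define the force of level $n$ by
\[
f_n(x)=\int_{Q^n(x)\setminus Q^{n+1}(x)}K(x-y)\dif\nu(y),
\]
and split it as $f_n=f_n^R+f_n^W$ according to $K=R+W$. By \eqref{riemann},
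\begin{equation}\label{fR}
|f_n|\le C\tth_n,\qquad f_n^R=\tth_n\big(F(a_n)+O(\delta)+o(1)\big).
\end{equation}
For $n$ in a block $j\le2k-1$, Lemma~\ref{wells} gives
\begin{equation}\label{fW}
f_n^W(x)=-\eps\tth_n\Big(\bE^\nu_{y\in Q^n}\ip{\zeta}{p(x)-p(y)}\,\zeta+o(1)\Big).
\end{equation}
The matrix $M_n=\bE^\nu_{y\in Q^n}\,\zeta\otimes\zeta$ equals $M(a_n)+o(1)$, with an additional error $O(\delta)$ only when $n=jL$.

\subsection{Interaction of two blocks}
For $P\in\cQ_j$ let
\[
E_P(x)=\int_{\bR^d\setminus P}K(x-y)\dif\nu(y)=\sum_{n<jL}f_n(x)\quad(x\in P),\qquad\Phi(P)=\bE^\nu_PE_P .
\]
Our aim is to arrange $\Phi(S)=\Phi(P)$ for all $S\in\cQ(P)$. We first show that the exterior field nearly cancels the load.

\begin{lemma}\label{ext}
Let $P\in\cQ_j$, $1\le j\le2k$. There are a vector $c_P$ and a matrix $G_P=O(\delta L^{-2/3})$ such that, for $x\in S\in\cQ(P)$,
\[
E_P(x)=c_P-\kappa(P)(I+G_P)\Lambda(S)+o(1)\tth(P).
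\]
\end{lemma}
\begin{proof}
For $n<jL$, separation and \eqref{riemann} give $\osc_Pf_n^R\le C\tth_n\lambda^{jL-n-s/d}$. For $n$ in a block $i\le j-2$, the Lipschitz bound of Lemma~\ref{wells} gives
\[
\osc_Pf_n^W\le C\tth_n\,\ell_j/h_{i+2}=C\tth_n\lambda^{1-\gamma}\lambda^{(j-i-2)L}.
\]
Since $\tth_n\le10^{jL-n}\tth(P)$, all these oscillations add up to $o(1)\tth(P)$.

There remain the terms $f_n^W$ with $n$ in block $j-1$. By \eqref{fW}, on $P$ each of them is a constant plus $-\eps\tth_n(M_nU(S)+o(1))$. We have $\tth_n=\kappa(P)\theta_n$, except at the first level of that block, where there is a further factor $1+O(\delta)$. Hence
\[
\sum_n\tth_nM_n=\kappa(P)\big(\mathbf M(P)+O(\delta)\theta(\hat P)\big)=\kappa(P)(I+G_P)\mathbf M(P),
\]
and $G_P=O(\delta L^{-2/3})$ by \eqref{load}. Now apply \eqref{U}.
\end{proof}

The response to $v$ is described by the following operator on functions $\cQ(P)\to\bR^d$:
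\[
\cL_Pv(S)=\sum_{n\text{ in block }j}\frac{\theta_n(S)}{\theta(P)}\,
\bE^\pi_{S'\subset Q^n(S)}\ip{\zeta_n}{v(S)-v(S')}\,\zeta_n,
\]
where $\zeta_n=a_n(S)-a_n(S')$.

\begin{lemma}\label{rigid}
The operator $\cL_P$ is invertible on $\cR_P^\perp$, and $\|v\|_\infty\le C_L\|\cL_Pv\|_\infty$ for $v\in\cR_P^\perp$.
\end{lemma}
\begin{proof}
The term of level $n$ is symmetric and non-negative on $L^2(Q,\pi)$ for each cell $Q$ of level $n$, and it annihilates $\cR_P$.

Let $v\in\cR_P^\perp$. Let $a$ be the centered digit $a_{jL}-\bE^\pi_Pa_{jL}$, with covariance $\Sigma\ge cI$. Then $\bE v=0$, and $X=\bE\,v\otimes a$ is symmetric. For an independent copy $(a',v')$ of $(a,v)$ we get
\[
\tfrac12\bE\ip{a-a'}{v-v'}^2=\bE\ip av^2+(\tr X)^2+\bE\ip{\Sigma v}v+\tr(X^2)\ge c\,\bE|v|^2 .
\]
The left-hand side is the quadratic form of the first term of $\cL_P$. This proves invertibility. With $N(Q)=(\bE_Q^\pi|v|^2)^{1/2}$, it also gives $N(P)\le C\|\cL_Pv\|_\infty$.

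Now let $Q\subset P$ be a cell of level $l$, $jL<l\le(j+1)L$, and average $\ip{\cL_Pv}{v}$ over $Q$. The levels $n\ge l$ contribute a non-negative amount. A level $n<l$ contributes a non-negative diagonal part, which is at least $cN(Q)^2$ for $n=jL$, and an error of size at most $CN(Q)N(Q^n)$. Thus
\[
N(Q)\le C\|\cL_Pv\|_\infty+C\sum_{jL\le n<l}N(Q^n).
\]
Induction on $l$ finishes the proof.
\end{proof}

Write $a=a_{jL}$ and $\bar a=\bE^\nu_Pa$. For antisymmetric $A$ define the torque
\[
\tau_P(A)=\bE^\nu_{S\in\cQ(P)}\ip{A(a-\bar a)}{\Phi(S)} .
\]

\begin{lemma}\label{linear}
Let $P\in\cQ_j$, $1\le j\le2k-1$. For $S\in\cQ(P)$ and $\|A\|\le1$ we have
\begin{align}
\frac{\Phi(S)-c_P}{\tth(P)}&=-\eps\cL_Pv(S)+O_L(\delta)+o(1),\label{force}\\
\frac{\tau_P(A)}{\tth(P)}&=-(A_P,A)+O(\delta^2+\delta L^{-2/3})+o(1).\label{torque}
\end{align}
\end{lemma}
\begin{proof}
Let $f$ be the sum of the $f_n$ over block $j$, so that $\Phi(S)=\bE^\nu_S(E_P+f)$. The $\nu$-mean of $U(Q_{j+2})$ over any cell of $\cQ_{j+1}$ is $O(\delta)+o(1)$. Hence \eqref{fR} and \eqref{fW} give
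\[
\bE^\nu_Sf=\kappa(P)\Lambda(S)+\tth(P)\big(-\eps\cL_Pv(S)+O_L(\delta)+o(1)\big).
\]
Adding Lemma~\ref{ext}, we obtain \eqref{force}.

Since $K$ is odd and $K(x-y)$ is parallel to $x-y$, symmetrization gives
\[
\int_P\ip{A(x-x_0)}{f(x)}\dif\nu(x)=0\quad\text{for every }x_0 .
\]
For a suitable $x_0$ we have $x-x_0=\ell_j(a-\bar a+o(1))$ on $P$. Also $|f|\le C_L\tth(P)$. So $f$ contributes only $o(1)\tth(P)$ to $\tau_P(A)$.

Given $a$, the other digits of the block have the same law under $\nu$ as under $\pi$. By Lemma~\ref{ext} and \eqref{condload}, the contribution of $E_P$ is therefore
\[
-\tth(P)\Big(\int\ip{A(x-\bar a)}{(I+G_P)F(x)}\,(1+\varphi_{A_P}(x))\dif\rho(x)+o(1)\Big).
\]
Both $\bar a$ and $\int F(1+\varphi_{A_P})\dif\rho$ are $O(\delta)+o(1)$. Now \eqref{torque} follows from \eqref{notorque} and \eqref{inner}.
\end{proof}

\subsection{Proof of Proposition~\ref{gadget}}
The parameters \eqref{box} of all cells together range over a finite-dimensional compact convex set. Define new parameters by
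\[
v^{\rm new}=v+\frac{\cL_P^{-1}\Pi_P\Phi}{\eps\tth(P)}\ \text{ on }\cQ(P),\qquad
(A_P^{\rm new},\cdot)=(A_P,\cdot)+\frac{\tau_P}{\tth(P)} .
\]
They depend continuously on the old ones. By Lemmas~\ref{rigid} and~\ref{linear},
\[
\|v^{\rm new}\|_\infty\le C_L\delta+o(1),\qquad\|A_P^{\rm new}\|\le C(\delta^2+\delta L^{-2/3})+o(1).
\]
Choosing $L$, $\delta$, and $\lambda$ in this order, independently of $k$, we ensure that the new parameters satisfy \eqref{box}. By Brouwer's theorem there is a fixed point. Let $\nu$ be the corresponding measure.

At the fixed point $\Pi_P\Phi=0$, so $\Phi=b+Aa$ on $\cQ(P)$ with $A$ antisymmetric. Moreover, $0=\tau_P(A)=\bE^\nu_P|A(a-\bar a)|^2$. Hence $\Phi$ is constant on $\cQ(P)$. Its $\nu$-mean is $\Phi(P)$, because $K$ is odd. Thus along every word
\begin{equation}\label{exact}
\Phi(Q_{2k})=\Phi(Q_{2k-1})=\dots=\Phi(Q_1)=O_L(1).
\end{equation}

Call the passage of a word through a block \emph{good} if its last step has type $2$. A good passage is not affected by the change of weights, so it multiplies $\tth$ by a fixed number $g=2+o(1)$. Any other passage multiplies $\tth$ by at most $1/3$. With $H=g^k$ it follows that $\tth\le2H$ on all cells, and $\tth\le1$ on $\cQ_{2k}$.

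(i) A ball of radius $r\in[\lambda^{n+1},\lambda^n]$ meets at most one cell of level $n$, and at most $C(1+(r/\lambda^n)^d\lambda^{-s})$ of its children. Each child has mass at most $2H\lambda^{(n+1)s}$, so the ball has mass at most $CHr^s$. The radii $r>1$ and $r<\ell_{2k+1}$ are immediate.

(ii) Let $x\in P\in\cQ_{2k}$. By \eqref{exact} and Lemma~\ref{ext}, $|E_P(x)|\le C_L$. By \eqref{fR}, the forces of the last block add up to at most $C_L$. The ball containing $x$ contributes at most $C$.

(iii) By Kolmogorov's inequality, the probability of a stop in a given block is at most $CL^{-1/3}+o(1)\le1/10$. Since $\rho(Z')\le1/10$, each of the first $k$ passages is good with conditional probability at least $3/4$. So the cells of $\cQ_k$ with $\tth=H$ have total mass at least $(3/4)^k\ge H^{-1/2}$. Take $r_*=C\ell_k$. \qed

\section{Consequences for sets of finite measure}

\subsection{Proof of Theorem~\ref{main}}
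In part (b) with odd $d$ we work in a hyperplane and extend $m$ to the whole sphere, keeping it smooth, even, and close to $1$. So we may assume that Proposition~\ref{gadget} applies. Constants may now depend on $K$. With $q=\lambda^L$ we have $K(qx)=q^{-s}K(x)$. As in \cite{JN18}, we nest the measures at widely separated scales.

Choose powers $H_i$ of $g$ comparable to $i^{3/2}$, so that
\[
\sum_iH_i^{-1}<\infty,\qquad\sum_iH_i^{-1/2}=\infty .
\]
Let $\nu_i$ be the measure and $r_{*,i}$ the radius given by the proposition for $H=H_i$. For large $N_i$ we can approximate $\nu_i$ weakly by the uniform measure $\sigma_i$ on a set $X_i\subset\supp\nu_i$ of $N_i$ points that is $c_iN_i^{-1/d}$-separated. Here $c_i$ depends only on $\nu_i$.

We choose $N_i$ and scales $r_i\in q^{\bZ}$ inductively, starting from $r_1=1$. Put $\vartheta_i=r_i^{-s}/(N_1\cdots N_{i-1})$. Take $\varrho_i=r_{i+1}/r_i$ very small, and let $N_i=\lceil\vartheta_iH_{i+1}\varrho_i^{-s}\rceil$. Then $\vartheta_i$ is comparable to $1/H_i$ for all $i$. Since $s<d$, the separation of $X_i$ is much larger than $\varrho_i$. For small $\varrho_i$ we therefore have:
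\begin{enumerate}
\item $X_i$ is $100\varrho_i$-separated, and $100\varrho_i\le\min(1,r_{*,i})$;
\item $\sigma_i(B(x,r))\le CH_ir^s+1/N_i$ for all $x$ and $r$;
\item $\big|N_i^{-1}\sum_{x'\in X_i\setminus\{x\}}K(x-x'+e_{x'})\big|\le C$ whenever $x\in X_i$ and $|e_{x'}|\le10\varrho_i$;
\item $\sigma_i\{x:\sigma_i(B(x,2r_{*,i}))\ge H_ir_{*,i}^s/C\}\ge\frac12H_i^{-1/2}$.
\end{enumerate}
Properties (2)--(4) follow from (i)--(iii) by weak convergence. Small distances are controlled by separation, as in \eqref{riemann}.

Let $x_i$ be independent with laws $\sigma_i$, and let $\mu$ be the law of $\sum_ir_ix_i$. Let $\mu_k$ be the law of $\sum_{i<k}r_ix_i+r_ky$, where $y$ is independent of the $x_i$ and has law $\nu_k$. Then $\mu_k\to\mu$ weakly.

By (1), a ball of radius $r\le r_i$ meets at most one of the pieces obtained by fixing $x_1,\dots,x_{i-1}$. Such a piece has mass $\vartheta_ir_i^s$. If $r_{i+1}\le r\le r_i$, then (2) bounds the mass of the ball by $C\vartheta_iH_ir^s+\vartheta_{i+1}r_{i+1}^s\le Cr^s$. Using (i) for $\mu_k$ at radii below $r_k$, we see that $\mu$ and all $\mu_k$ satisfy \eqref{growth} uniformly. Moreover,
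\begin{equation}\label{lower}
\sup_x r_i^{-s}\mu(B(x,r_i))\le\vartheta_i\to0 .
\end{equation}

Splitting the integral according to the first index at which two points differ, we get from (3) and (ii) that
\[
|K*\mu_k|\le C\sum_i\vartheta_i\le C\quad\text{on }\supp\mu_k .
\]
Hence $|\ip{T\mu_k}f_{\mu_k}|\le C\int|f|\dif\mu_k$. This passes to the limit, and Lemma~\ref{T1} shows that $T$ is bounded on $L^2(\mu)$.

By (4) and the second Borel--Cantelli lemma, the upper $s$-density of $\mu$ lies between two positive constants at $\mu$-almost every point. Choose a compact set $E$ of such points with $\mu(E)>0$. By the density theorem \cite[Theorem~6.9]{Mat}, the measures $\mu|_E$ and $\cH^s|_E$ are comparable. Thus $0<\cH^s(E)<\infty$, the measure $\cH^s|_E$ satisfies \eqref{growth}, and $T$ is bounded on $L^2(\cH^s|_E)$. Its lower density vanishes by \eqref{lower}. \qed

\subsection{Proof of Corollary~\ref{cor}}
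A rectifiable set of finite measure has positive density almost everywhere \cite[Chapter~16]{Mat}. So $E$ is purely unrectifiable when $s\in\bZ$. For $d=2$ and $s=1$, the kernel $mR$ is the complex conjugate of $m(z)/z$.

The upper density of $\cH^s|_E$ is positive almost everywhere. Hence, for a cube containing $E$, the inner integral in \eqref{wolff} is almost everywhere infinite, for every $p$.

Finally, Jaye and Nazarov \cite[Proposition~3.2]{JN19} proved the following for homogeneous odd Calder\'on--Zygmund kernels. If zero is the only reflectionless measure with growth \eqref{growth}, then there is $p<\infty$ such that every measure with \eqref{growth} on which the operator is bounded satisfies \eqref{wolff}. This conclusion fails for the kernels in part (b), so they have non-zero reflectionless measures. \qed

\section{Ahlfors regular measures}\label{AD}

To justify the comparison made in the introduction, we check that Vihtil\"a's theorem covers our kernels. The argument is that of \cite{Vih}, which builds on \cite{MPr}.

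\begin{prop}
Let $m$ be even, with $0<c\le m\le C$ and $|\nabla m(x)|\le C/|x|$. If the singular integral with kernel $mR$ is bounded on $L^2(\mu)$ for a non-zero Ahlfors $s$-regular measure $\mu$, then $s$ is an integer.
\end{prop}
\begin{proof}
Consider pairs $(\mu',m')$ such that $m'$ satisfies the hypotheses on $m$, the measure $\mu'\ne0$ is Ahlfors $s$-regular at all scales, and
\[
\sup_{x\in\supp\mu'}\ \sup_{0<r<t<\infty}\Big|\int_{r<|x-y|\le t}(m'R)(x-y)\dif\mu'(y)\Big|<\infty .
\]
By weak compactness and the Arzel\`a--Ascoli theorem, blow-ups of such a pair at a point of its support converge along a subsequence to another such pair.

Such pairs exist. Indeed, by the weak type of maximal truncations \cite{NTV98}, the corresponding integrals for $(\mu,m)$ with $t\le1$ are uniformly bounded on a set of positive measure. Blow up at a density point of this set. By regularity, every point of the limiting support is a limit of rescaled points of the set.

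Choose a pair for which the affine span $V$ of $\supp\mu'$ has minimal dimension. If $\supp\mu'=V$, then $s=\dim V$. Otherwise some open ball of $V$ misses the support and touches it. Blowing up at a point of contact, we may assume that $0\in\supp\mu'\subset\{y\in V:\ip ye\ge0\}$ for a unit vector $e\in V$. Since $m'\ge c$, the bound at $x=0$ gives
\[
\int\ip ye\,|y|^{-s-1}\dif\mu'(y)<\infty .
\]
A further blow-up at $0$ is therefore supported in $V\cap e^\perp$, which contradicts minimality.
\end{proof}

\begin{thebibliography}{NTV03}

\bibitem[AA]{AA} S. Aubry and G. Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}, Phys. D 43 (1990).

\bibitem[Dav98]{Dav98} G. David, \emph{Unrectifiable 1-sets have vanishing analytic capacity}, Rev. Mat. Iberoam. 14 (1998).

\bibitem[Dav01]{Dav01} G. David, \emph{Des int\'egrales singuli\`eres born\'ees sur un ensemble de Cantor}, C. R. Acad. Sci. Paris 332 (2001).

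\bibitem[ENV]{ENV} V. Eiderman, F. Nazarov, and A. Volberg, \emph{The $s$-Riesz transform of an $s$-dimensional measure in $\bR^2$ is unbounded for $1<s<2$}, J. Anal. Math. 122 (2014).

\bibitem[Huo]{Huo} P. Huovinen, \emph{A nicely behaved singular integral on a purely unrectifiable set}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem[JN18]{JN18} B. Jaye and F. Nazarov, \emph{Three revolutions in the kernel are worse than one}, Int. Math. Res. Not. (2018).

\bibitem[JN19]{JN19} B. Jaye and F. Nazarov, \emph{Reflectionless measures for Calder\'on--Zygmund operators II: Wolff potentials and rectifiability}, J. Eur. Math. Soc. 21 (2019); numbering as in arXiv:1507.08329.

\bibitem[JNRT]{JNRT} B. Jaye, F. Nazarov, M. C. Reguera, and X. Tolsa, \emph{The Riesz transform of codimension smaller than one and the Wolff energy}, Mem. Amer. Math. Soc. 266 (2020).

\bibitem[L\'eg]{Leg} J. C. L\'eger, \emph{Menger curvature and rectifiability}, Ann. of Math. 149 (1999).

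\bibitem[MaP]{MaP} J. Mateu and L. Prat, \emph{$L^2$-bounded singular integrals on a purely unrectifiable set in $\bR^d$}, Ann. Fenn. Math. 46 (2021).

\bibitem[MPV]{MPV} J. Mateu, L. Prat, and J. Verdera, \emph{The capacity associated to signed Riesz kernels, and Wolff potentials}, J. Reine Angew. Math. 578 (2005).

\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[MPr]{MPr} P. Mattila and D. Preiss, \emph{Rectifiable measures in $\bR^n$ and existence of principal values for singular integrals}, J. London Math. Soc. 52 (1995).

\bibitem[NToV]{NToV} F. Nazarov, X. Tolsa, and A. Volberg, \emph{The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions}, Publ. Mat. 58 (2014).

\bibitem[NTV98]{NTV98} F. Nazarov, S. Treil, and A. Volberg, \emph{Weak type estimates and Cotlar inequalities for Calder\'on--Zygmund operators on nonhomogeneous spaces}, Int. Math. Res. Not. (1998).

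\bibitem[NTV03]{NTV03} F. Nazarov, S. Treil, and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003).

\bibitem[OAI]{OAI} OpenAI, \emph{Riesz transforms and uniform rectifiability in higher codimension}, preprint, September 2026, github.com/openai/math.

\bibitem[Pra]{Pra} L. Prat, \emph{Potential theory of signed Riesz kernels: capacity and Hausdorff measure}, Int. Math. Res. Not. (2004).

\bibitem[Tol01]{Tol01} X. Tolsa, \emph{Littlewood--Paley theory and the $T(1)$ theorem with non-doubling measures}, Adv. Math. 164 (2001).

\bibitem[Tol26]{Tol26} X. Tolsa, \emph{Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions}, arXiv:2607.16457.

\bibitem[Vih]{Vih} M. Vihtil\"a, \emph{The boundedness of Riesz $s$-transforms of measures in $\bR^n$}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem[VZ]{VZ} A. Volberg and P. Zorin-Kranich, \emph{Sparse domination on non-homogeneous spaces with an application to $A_p$ weights}, Rev. Mat. Iberoam. 34 (2018).

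\end{thebibliography}
\end{document}
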